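# The quantum queer superalgebra is a Drinfeld twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Olshanski's quantum queer superalgebra $U_q(\mathfrak q(n))$, completed at $q=1$, is isomorphic to $U(\mathfrak q(n))[[\hbar]]$, and that its coproduct is a twist of the classical one. It follows that the quantum and classical categories $\mathcal O$ are equivalent. We deduce the classical limit theorem of Grantcharov, Jung, Kang and Kim for every highest weight, which proves their conjecture. We also determine the center of $U_q(\mathfrak q(n))$, solving a problem raised by Savage. The key step is general: every finite-dimensional coboundary Lie superbialgebra has a twist quantization with undeformed Lie bracket.

## 1. Introduction

### Definitions

All objects are $\mathbb Z/2$-graded, and all tensor operations follow the sign rule. Put $q=e^{\hbar/2}$ and $\xi=q-q^{-1}$, so that $\mathbb C(q)\subset\mathbb C((\hbar))$.

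Let $V=\mathbb C^{n|n}$ have basis $v_i$, $i\in\{\pm1,\dots,\pm n\}$, with parity $p(i)=1$ exactly when $i<0$. The queer Lie superalgebra $\mathfrak g=\mathfrak q(n)$ is spanned by the matrices $G_{ij}=E_{ij}+E_{-i,-j}$. Let $\mathfrak t$ be the span of $k_a=G_{aa}$, $1\le a\le n$. Write $U=U(\mathfrak g)$, and write $\Delta_0$ for the usual coproduct of any enveloping algebra. Set
$$S=\sum_{a=1}^n\big(q^{k_a}\otimes E_{aa}+q^{-k_a}\otimes E_{-a,-a}\big)+\xi\sum_{i<j}(-1)^{p(i)}G_{ji}\otimes E_{ij}.$$
Let $P$ be the flip of $V\otimes V$, and let $T=PS$. By Olshanski [O],
$$S_{12}S_{13}S_{23}=S_{23}S_{13}S_{12},\qquad T-T^{-1}=\xi. \tag{1}$$

The $\mathbb C(q)$-superalgebra $U_q=U_q(\mathfrak q(n))$ is generated by the entries of $L=\sum_{i\le j}L_{ij}\otimes E_{ij}$. Its relations and coproduct are
$$L_{ii}L_{-i,-i}=1,\qquad L_{12}L_{13}S_{23}=S_{23}L_{13}L_{12},\qquad(\Delta_q\otimes1)L=L_{13}L_{23}. \tag{2}$$
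It acts on $\mathbb C(q)\otimes V$ by $L\mapsto S$. Following [GJKK], put $q^{k_a}=L_{aa}$ and
$$(e_i,\ f_i,\ e_{\bar i},\ f_{\bar i},\ k_{\bar i})=\xi^{-1}(-L_{-i-1,-i},\ L_{i,i+1},\ -L_{-i-1,i},\ -L_{-i,i+1},\ -L_{-i,i}).$$
We call these the Chevalley generators. Their classical counterparts are $G_{i,i+1}$, $G_{i+1,i}$, $G_{i,-i-1}$, $G_{i+1,-i}$ and $G_{i,-i}$.

Let $A=\mathbb C[q]_{(q-1)}$. Let $U_A$ be the $A$-subalgebra generated by the Chevalley generators and by $q^h$ and $(q^h-1)/(q-1)$ for $h\in\bigoplus\mathbb Zk_a$.

For $\lambda\in\mathbb Z^n$, let $V(\lambda)$ and $V^q(\lambda)$ be the simple highest weight modules over $U$ and $U_q$. They are defined up to the parity shift $\Pi$. Put $m_\lambda=2$ if the number of nonzero $\lambda_i$ is even and
$$\prod_{\lambda_i\ne0}\frac{q^{2\lambda_i}-q^{-2\lambda_i}}{q^2-q^{-2}}$$
is not a square in $\mathbb C(q)$. Otherwise put $m_\lambda=1$.

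### Previous results

Drinfeld [D] proved that the quantum group of a semisimple Lie algebra is a twist of its enveloping algebra. Geer [Ge1, Ge2] extended this, with the resulting equality of characters, to Lie superalgebras of types A–G. Drinfeld's proof uses Whitehead's lemmas and Geer's uses quasitriangularity. Neither is available for $\mathfrak q(n)$.

For $\mathfrak q(n)$, Grantcharov, Jung, Kang and Kim [GJKK, Theorem 5.14] determined the classical limit and the character of $V^q(\lambda)$ when $\lambda$ is a strict partition. They conjectured the same result for the dominant weights that satisfy the generic character formula. To our knowledge this conjecture has remained open.

Savage [Sa] constructed central elements of $U_q$ called bubbles. He stated the Harish-Chandra description of the center as an open problem, and expected the bubbles, together with the obvious central elements, to generate the center.

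Enriquez and Halbout [EH1] stated twist quantization of coboundary Lie bialgebras as an open problem. They later obtained a twist after an unspecified formal deformation of the Lie algebra ([EH2]; see [Ha, §6.2]). A deformed bracket does not allow one to compare representations.

### New results

**Theorem A.** *There are an injective $\mathbb C(q)$-superalgebra map $\iota:U_q\to U((\hbar))$ and an even $\mathfrak t$-invariant element $F\in1+\hbar(U\otimes U)[[\hbar]]$ with the following properties.*

1. *$\iota(q^h)=e^{\hbar h/2}$, and each Chevalley generator maps to its classical counterpart modulo $\hbar$.*
2. *$\iota$ identifies the $(q-1)$-adic completion of $U_A$ with $U[[\hbar]]$.*
3. *$(\iota\otimes\iota)\Delta_q(x)=F^{-1}\Delta_0(\iota x)F$ for all $x\in U_q$.*

**Theorem B.**

1. *Over $\mathbb C((\hbar))$, the categories $\mathcal O$ of $\mathfrak q(n)$ and of $U_q$, with arbitrary complex weights, are isomorphic. The isomorphism preserves weight spaces, and it preserves tensor products up to natural isomorphism.*
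2. *If $q$ is specialized to a transcendental complex number, the complex categories $\mathcal O$ with integer weights are equivalent, by an equivalence preserving characters.*
3. *For every $\lambda\in\mathbb Z^n$, dominant or not, $\operatorname{ch}V^q(\lambda)=m_\lambda\operatorname{ch}V(\lambda)$. The classical limit of $V^q(\lambda)$ is $V(\lambda)$ or $\Pi V(\lambda)$ if $m_\lambda=1$. It is $V(\lambda)\oplus\Pi V(\lambda)$ if $m_\lambda=2$.*

Part 3 contains the conjecture of [GJKK]. Combined with the classical formulas of Penkov–Serganova [PS] and Brundan [B], it gives the character of every finite-dimensional $V^q(\lambda)$.

Put $x_i=q^{2k_i}$ and $\kappa=q^{k_1+\dots+k_n}$. Let $\Lambda_n$ be the algebra of symmetric Laurent polynomials $f(x_1,\dots,x_n)$ over $\mathbb C(q)$ such that $f(x_1,\dots,x_{n-2},t,t^{-1})$ is independent of $t$. The last condition is empty for $n\le1$.

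**Theorem C.** *The supercenter of $U_q$ is even, and the Harish-Chandra map identifies it with $\Lambda_n\oplus\kappa\Lambda_n$. It is generated by $\kappa^{\pm1}$ and the bubbles $\operatorname{tr}(X^k)$, $k\ge1$, defined in §5.*

**Theorem D.** *Let $\mathfrak g$ be any finite-dimensional complex Lie superbialgebra with cobracket $\delta(x)=[\Delta_0(x),r_0]$, where $r_0\in\Lambda^2\mathfrak g$ is even. There is an even counital element $F=1+\hbar r_0/2+O(\hbar^2)$ of $U(\mathfrak g)^{\otimes2}[[\hbar]]$ such that $F^{-1}\Delta_0F$ is coassociative. Equivalently, the associator of $F$ is $\mathfrak g$-invariant.*

We make no claim about algebraic values of $q$.

### Quoted results

Besides (1) and the existence of the Drinfeld associator, we use the following.

**(G1)** [GJKK, Theorems 2.1 and 2.3, Proposition 5.3]. The Chevalley generators and the $q^h$ generate $U_q$. Multiplication gives $U_q=U_q^-\otimes U_q^0\otimes U_q^+$ and $U_A=U_A^-\otimes U_A^0\otimes U_A^+$. The outer factors are generated by the $f_i,f_{\bar i}$ and by the $e_i,e_{\bar i}$. The algebra $U_q^0$ is the Clifford algebra over $\mathbb C(q)[q^{\pm k_1},\dots,q^{\pm k_n}]$ on anticommuting generators $k_{\bar i}$, with $k_{\bar i}^2=(q^{2k_i}-q^{-2k_i})/(q^2-q^{-2})$.

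**(G2)** [GJKK, Theorem 5.11]. There is a surjective algebra map $U\to U_A/(q-1)U_A$ that matches the Chevalley generators and sends $h$ to $(q^h-1)/(q-1)$.

**(G3)** [GJKK, Lemma 3.1 and Corollary 3.9]. The element $k_{\bar i}$ kills $V^q(\lambda)_\lambda$ when $\lambda_i=0$, and $\dim V^q(\lambda)_\lambda=m_\lambda\dim V(\lambda)_\lambda$. If $m_\lambda=2$, then $V^q(\lambda)\cong\Pi V^q(\lambda)$, whereas $V(\lambda)\not\cong\Pi V(\lambda)$.

**(S)** [Se], see also [Go]. The supercenter of $U$ is even. Its eigenvalues on the modules $V(\lambda)$ identify it with the algebra of symmetric polynomials $f(\lambda)$ such that $f(\lambda_1,\dots,\lambda_{n-2},t,-t)$ is independent of $t$.

## 2. Manin triples with an invariant complement

In this section $(\mathfrak d,\mathfrak g,\mathfrak b)$ is any finite-dimensional Manin supertriple with an even invariant form. Put $U=U(\mathfrak g)$ and $D=U(\mathfrak d)$. Write the Casimir tensor as $\Omega=r+r_{21}$ with $r\in\mathfrak g\otimes\mathfrak b$. The cobracket $\delta(x)=[\Delta_0(x),r]$ of $\mathfrak g$ is dual to the bracket of $\mathfrak b$.

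Let $\Phi=\Phi_{KZ}(\hbar\Omega_{12},\hbar\Omega_{23})=1+O(\hbar^2)$. The associator $\Phi$ and the braiding $\beta=\mathrm{flip}\circ e^{\hbar\Omega/2}$ make $\mathfrak d$-modules, with morphism spaces $\operatorname{Hom}_{\mathfrak d}[[\hbar]]$, into a braided category [D, Ge1].

By a *twist* we mean an even counital element $J=1+\hbar r/2+O(\hbar^2)$ of $(D\otimes D)[[\hbar]]$ satisfying
$$\Phi\,(\Delta_0\otimes1)(J)\,J_{12}=(1\otimes\Delta_0)(J)\,J_{23}. \tag{3}$$
By Drinfeld's twisting construction,
$$\Delta=J^{-1}\Delta_0J,\qquad R=J_{21}^{-1}e^{\hbar\Omega/2}J=1+\hbar r+O(\hbar^2)$$
make $D[[\hbar]]$ a quasitriangular bialgebra. In particular $\Delta^{op}=R\Delta R^{-1}$, $(\Delta\otimes1)R=R_{13}R_{23}$, and $R$ satisfies the Yang–Baxter equation. Call $J$ *adapted* if
$$R\in(U\otimes D)[[\hbar]]\qquad\text{and}\qquad\Delta(U)\subset(U\otimes U)[[\hbar]].$$

**Proposition 1.** *Suppose $\mathfrak d=\mathfrak g\oplus\mathfrak p$ with $[\mathfrak g,\mathfrak p]\subset\mathfrak p$. Then an adapted twist exists. It can be chosen invariant under every even element of $\mathfrak g$ that normalizes $\mathfrak b$.*

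We start from the twist of Etingof and Kazhdan [EK], described through coalgebras as in Ševera [Šev]. The new point is the gauge transformation in Steps 2 and 3.

*Proof.* **Step 1: the initial twist.** Let $C=D/D\mathfrak g$ and $B=D/D\mathfrak b$, with canonical generators $c_0,b_0$. Let $\Delta_C,\Delta_B$ be the coproducts induced by $\Delta_0$. Since $\Omega$ kills $c_0\otimes c_0$ and $b_0\otimes b_0$, both $C$ and $B$ are cocommutative coalgebras in the braided category. Hence $M=C\otimes B$ is a coalgebra there, with
$$\Delta_M=(1\otimes\beta_{C,B}\otimes1)(\Delta_C\otimes\Delta_B),$$
where associators are understood.

By PBW, $M$ is a free $D$-module on $m=c_0\otimes b_0$. Define $J$ by $\Delta_M(m)=J(m\otimes m)$. The coalgebra axioms give (3) and counitality. Since $\Omega(b_0\otimes c_0)=r(b_0\otimes c_0)$, the linear term of $J$ is $\hbar r/2$. So $J$ is a twist.

The map $\mathrm{pr}=1\otimes\varepsilon:M\to C$ is a coalgebra morphism. The hexagon axiom and $\beta\Delta_C=\Delta_C$ give
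$$\beta_{C,M}(\mathrm{pr}\otimes1)\Delta_M=\beta_{C,M}(\Delta_C\otimes1)=(1\otimes\beta_{C,B})(\Delta_C\otimes1)=(1\otimes\mathrm{pr})\Delta_M.$$
Evaluate these two facts at $m$ and identify $M$ with $D$. With $c=c_0$, we obtain
$$J(c\otimes c)=\Delta_C(c),\qquad R(c\otimes1)=c\otimes1. \tag{4}$$

**Step 2: an equivariant homotopy.** Let $\mathfrak g$ act on $C$ by left multiplication and on $D$ by the adjoint action. Let $\sigma$ be symmetrization. By PBW,
$$D=\bigoplus_{k\ge0}\sigma(S^k\mathfrak p)\,U.$$
Each summand is a $U$-subbimodule, because $[\mathfrak g,\mathfrak p]\subset\mathfrak p$. So the projection $\pi:D\to U$ onto the summand $k=0$ is a $U$-bimodule map.

Define $\tau:D\to C\otimes D$ by $\tau(x)=\Delta_0(x)(c_0\otimes1)$. Since $\sigma$ is a coalgebra map, $(1\otimes\pi)\tau$ sends $\sigma(s)y$ to $\sigma(s)c_0\otimes y$, for $s\in S\mathfrak p$ and $y\in U$. It is therefore an isomorphism of $\mathfrak g$-modules $D\cong C\otimes U$. Under this isomorphism $\tau$ becomes $\Delta_C\otimes1$.

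Consider the maps $D\xrightarrow{d^0}C\otimes D\xrightarrow{d^1}C\otimes C\otimes D$ given by
$$d^0x=\tau(x)-c_0\otimes x,\qquad d^1y=c_0\otimes y-(\Delta_C\otimes1)y+(1\otimes\tau)y.$$
For $k=1,2$, define $\mathsf h:C^{\otimes k}\otimes D\to C^{\otimes(k-1)}\otimes D$ as follows. Identify the source with $C^{\otimes(k+1)}\otimes U$, and apply the counit to the last copy of $C$. The map $\mathsf h$ is $\mathfrak g$-equivariant, and the counit axiom gives
$$\mathsf hd^0=1-\pi\ \text{ on }D,\qquad d^0\mathsf h+\mathsf hd^1=1\ \text{ on }C\otimes D. \tag{5}$$
In particular, $\ker d^0=U$.

**Step 3: gauge transformation.** Let $u\in1+\hbar^2D[[\hbar]]$ be even with $\varepsilon(u)=1$. The replacement
$$(J,c)\longmapsto\big(\Delta_0(u)J(u\otimes u)^{-1},\ uc\big)$$
takes twists to twists, conjugates $R$ by $u\otimes u$, and preserves (4). Put
$$j=J(c\otimes1)=\sum_k\hbar^kj_k\in(C\otimes D)[[\hbar]].$$
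The replacement sends $j$ to $\Delta_0(u)\,j\,u^{-1}$, where right multiplication is in the factor $D$. We show that $j$ can be made $\mathfrak g$-invariant.

For $c'\in C$, $x\in D$ and $y\in C\otimes D$, define $(c'\otimes x)\star y=c'\otimes\Delta_0(x)y$. This bilinear operation is $\mathfrak g$-equivariant. Apply (3) to $c\otimes c\otimes1$ and use (4). This gives
$$\Phi\,(\Delta_C\otimes1)j=j\star j. \tag{6}$$

We have $j_0=c_0\otimes1$ and $j_1=0$. Suppose that $j_0,\dots,j_{k-1}$ are invariant, with $k\ge2$. In the coefficient of $\hbar^k$ in (6), the terms containing $j_k$ combine to $d^1j_k$. All other terms are invariant, because $\Phi$ is invariant. So $d^1j_k$ is invariant.

Take $u=1-\hbar^k(\mathsf hj_k-\varepsilon(\mathsf hj_k))$. The replacement leaves $j_0,\dots,j_{k-1}$ unchanged. By (5), it turns $j_k$ into
$$j_k-d^0\mathsf hj_k=\mathsf hd^1j_k,$$
which is invariant. The successive replacements converge $\hbar$-adically. We may therefore assume that $j$ is invariant.

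**Step 4: the new twist is adapted.** Invariance says that $\Delta_0(x)j=jx$ for $x\in\mathfrak g$, and hence for all $x\in U$. Equivalently, $\Delta(x)(c\otimes1)=c\otimes x$ for $x\in U$. We claim that, for $Y\in(D\otimes D)[[\hbar]]$,
$$Y\in(U\otimes D)[[\hbar]]\iff(\Delta\otimes1)(Y)\,(c\otimes1\otimes1)=c\otimes Y. \tag{7}$$
We have just proved the forward implication. Conversely, if the equation holds, the lowest coefficient of $Y$ lies in $\ker d^0\otimes D=U\otimes D$. Subtract that term and repeat.

By (4), $R_{13}R_{23}(c\otimes1\otimes1)=c\otimes R$. So (7) gives $R\in(U\otimes D)[[\hbar]]$.

For $x\in U$, coassociativity shows that $Y=\Delta(x)$ satisfies the equation in (7). Thus $\Delta(x)\in(U\otimes D)[[\hbar]]$. The same is then true of $\Delta^{op}(x)=R\Delta(x)R^{-1}$. Hence $\Delta(x)\in(U\otimes U)[[\hbar]]$.

Finally, the construction depends only on $(\mathfrak d,\Omega,\mathfrak g,\mathfrak b,\mathfrak p)$. If $h\in\mathfrak g$ is even and normalizes $\mathfrak b$, the automorphisms $\exp(t\operatorname{ad}h)$ preserve these data. So they fix $J$. ∎

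For any adapted twist, put $F=(\pi\otimes\pi)J$. Apply the bimodule map $\pi\otimes\pi$ to the equation $J\Delta(x)=\Delta_0(x)J$. This gives
$$\Delta(x)=F^{-1}\Delta_0(x)F\qquad(x\in U[[\hbar]]). \tag{8}$$

**Proof of Theorem D.** Let $\mathfrak d$ be the Drinfeld double of $\mathfrak g$. The tensor $r-r_0\in\mathfrak g\otimes\mathfrak d$ is $\mathfrak g$-invariant. So it defines a $\mathfrak g$-module map $\mathfrak g^*\to\mathfrak d$, whose composite with $\mathfrak d\to\mathfrak d/\mathfrak g$ is bijective. Its image $\mathfrak p$ is an invariant complement to $\mathfrak g$, and $(\pi\otimes\pi)r=r_0$. Now apply Proposition 1 and (8). The element $F$ is counital because $\varepsilon\pi=\varepsilon$. ∎

## 3. Proof of Theorem A

Return to $\mathfrak g=\mathfrak q(n)$. Let $\mathfrak d=\mathfrak{gl}(V)$ with the supertrace form, so that $\Omega=P$. Let $\mathfrak b=\mathfrak a\oplus\mathfrak n$, where
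$$\mathfrak a=\operatorname{span}\{E_{aa}-E_{-a,-a}\},\qquad\mathfrak n=\operatorname{span}\{E_{ij}:i<j\}.$$
This is Olshanski's Manin triple. The subalgebra $\mathfrak t$ normalizes $\mathfrak b$. The $(-1)$-eigenspace of the automorphism $E_{ij}\mapsto E_{-i,-j}$ is an invariant complement to $\mathfrak g$.

The coefficient of $\hbar$ in $S$ lies in $\mathfrak g\otimes\mathfrak b$. By (1), adding its flip to it gives $P$. So that coefficient is $r$.

We first show that $S$ is rigid up to twists in $\Lambda^2\mathfrak t$.

**Lemma 2.** *Let $S'\in(\mathfrak g\otimes\mathfrak d)[[\hbar]]$ be an even $\mathfrak t$-invariant matrix satisfying both equations (1). If $S'=S+\hbar^kY+O(\hbar^{k+1})$ with $k\ge2$, then $Y\in\Lambda^2\mathfrak t$.*

*Proof.* The second equation in (1) says that $S_{21}S=1+\xi PS$. Comparing it for $S$ and $S'$ in degree $k$ gives $Y+Y_{21}=0$. Since $Y\in\mathfrak g\otimes\mathfrak d$, it follows that $Y\in\Lambda^2\mathfrak g$.

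Now compare the Yang–Baxter equations in degree $k+1$. Terms of higher than first order in $S'-S$ do not contribute, because $2k>k+1$. We obtain
$$[r_{12},Y_{13}+Y_{23}]+[Y_{12}+Y_{13},r_{23}]+[Y_{12}+Y_{32},r_{13}]=0.$$
The left side is minus the cyclic sum of $(\delta\otimes1)Y$. So, under $\mathfrak g\cong\mathfrak b^*$, the tensor $Y$ is a Chevalley–Eilenberg 2-cocycle of $\mathfrak b$.

For $a\in\mathfrak a$, the contraction $i_aY\in\mathfrak g$ is even and commutes with $\mathfrak t$. Hence it lies in $\mathfrak t$. Since $\delta(\mathfrak t)=0$, Cartan's formula gives
$$a\cdot Y=d(i_aY)+i_a(dY)=0.$$
So the bilinear form $Y$ on $\mathfrak b$ is invariant under $\mathfrak t\oplus\mathfrak a$, which is the algebra of all diagonal matrices.

For this algebra, $\mathfrak a$ has weight zero and the weights of $\mathfrak n$ are positive roots of $\mathfrak{gl}(V)$. Invariance therefore forces $Y(\mathfrak n,\mathfrak b)=0$. The annihilator of $\mathfrak n$ in $\mathfrak g$ is $\mathfrak t$, so $Y\in\Lambda^2\mathfrak t$. ∎

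Let $\rho:D\to\operatorname{End}V$ be the natural representation.

**Lemma 3.** *There is a $\mathfrak t$-invariant adapted twist with $(\rho\otimes\rho)R=S$.*

*Proof.* For a $\mathfrak t$-invariant adapted twist $J$, put $S'=(\rho\otimes\rho)R$. The first leg of $S'$ lies in $\rho(U)=\mathfrak g$, since $\mathfrak g$ is closed under matrix multiplication. The matrix $S'$ satisfies the Yang–Baxter equation. Also $PS'$ is conjugate to $Pe^{\hbar P/2}$, so it satisfies the second equation in (1). Finally, $S'\equiv S$ modulo $\hbar^2$.

Suppose $S'=S+\hbar^kY+O(\hbar^{k+1})$ with $k\ge2$. By Lemma 2, the element $W=-\hbar^kY/2$ lies in $\hbar^k\Lambda^2\mathfrak t$. Replace $J$ by $Je^W$. Since $J$ is $\mathfrak t$-invariant, both sides of (3) are multiplied on the right by $e^{W_{12}+W_{13}+W_{23}}$. So $Je^W$ is a twist.

Its coproduct is $e^{-W}\Delta e^W$ and its $R$-matrix is $e^WRe^W$. Hence it is adapted and $\mathfrak t$-invariant, and now $S'\equiv S$ modulo $\hbar^{k+1}$. Iterate and pass to the limit. ∎

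Fix such a twist, and put
$$\mathcal L=(1\otimes\rho)R=\sum_{i,j}\mathcal L_{ij}\otimes E_{ij},\qquad\mathcal L_{ij}\in U[[\hbar]].$$
The identities for $R$ show that $\mathcal L$ satisfies the last two equations of (2), with $\Delta$ in place of $\Delta_q$. It remains to find its diagonal and lower triangular entries.

The algebra $U$ acts faithfully on $\bigoplus_{d\ge1}V^{\otimes d}$. Indeed, the matrix coefficients of these modules span the polynomials on $\operatorname{End}V$ without constant term, and these separate distributions supported at the identity. Considering lowest coefficients in $\hbar$, we see that $U[[\hbar]]$ acts faithfully on the family $V^{\otimes d}[[\hbar]]$ through the iterates of $\Delta$.

In this action $\mathcal L$ becomes $S_{1,d+1}\cdots S_{d,d+1}$. This matrix is upper triangular in its last factor, with diagonal entries $(q^{\pm k_a})^{\otimes d}$. Also $\Delta(k_a)=\Delta_0(k_a)$, because $J$ is $\mathfrak t$-invariant. Faithfulness now gives
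$$\mathcal L_{ij}=0\quad(i>j),\qquad\mathcal L_{\pm a,\pm a}=e^{\pm\hbar k_a/2}.$$
Thus $L\mapsto\mathcal L$ defines a homomorphism $\iota$.

Since $R=1+\hbar r+O(\hbar^2)$, we have $\xi^{-1}\mathcal L_{ij}\equiv(-1)^{p(i)}G_{ji}$ modulo $\hbar$ for $i<j$. This proves part 1. Part 3 is (8).

By part 1, $\iota(U_A)\subset U[[\hbar]]$, and the induced map $U_A/(q-1)U_A\to U$ is a left inverse of the surjection in (G2). So it is bijective. Both $U_A$ and $U[[\hbar]]$ are torsion-free. By induction on $N$, the maps
$$U_A/(q-1)^NU_A\longrightarrow U[[\hbar]]/\hbar^NU[[\hbar]]$$
are therefore bijective. This proves part 2.

For injectivity it now suffices to show that $\bigcap_N(q-1)^NU_A=0$. Let $H_A$ be the $A$-algebra generated by the $q^h$ and $(q^h-1)/(q-1)$. The weight spaces of $U_A^\pm$ are finitely generated and torsion-free over $A$, hence free. So by (G1), the $A$-module $U_A$ is a direct sum of copies of $H_A$. The algebra $H_A$ embeds in $\mathbb C[k_1,\dots,k_n][[\hbar]]$, so it is $(q-1)$-adically separated. ∎

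## 4. Proof of Theorem B

Let $\mathbb K$ be a complete valued field extending $\mathbb C((\hbar))$. Let $Q_+$ be the monoid generated by the roots $\epsilon_i-\epsilon_{i+1}$.

The category $\mathcal O(\mathbb K)$ consists of the $\mathbb K\otimes U$-modules $M=\bigoplus_{\mu\in\mathbb C^n}M_\mu$ with finite-dimensional weight spaces, whose weights lie in finitely many sets $\nu-Q_+$. Define $\mathcal O_q(\mathbb K)$ in the same way for $\mathbb K\otimes_{\mathbb C(q)}U_q$, with $q^h$ acting on $M_\mu$ by $e^{\hbar\mu(h)/2}$. The isomorphism constructed below preserves submodules, so it also matches the finitely generated objects.

**Part 1.** Let $\mathcal R$ be either $U[\hbar]$ or $\iota(U_A)$. By Theorem A, each weight space $\mathcal R_\alpha$ is dense in $U_\alpha[[\hbar]]$. The induced topology on $\mathcal R_\alpha$ is its own $\hbar$-adic, respectively $(q-1)$-adic, topology.

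Let $M$ belong to the corresponding category. We claim that the image of $\mathcal R_\alpha$ in $\operatorname{Hom}(M_\mu,M_{\mu+\alpha})$ is bounded. Use the triangular decomposition. The even Cartan generators act on weight spaces by scalars in $\mathbb C[[\hbar]]$. Since the weights of $M$ are bounded above, only finitely many monomials of weight $\alpha$ of the form
$$(\text{word in the }f_i,f_{\bar i})\cdot(\text{product of distinct }k_{\bar i})\cdot(\text{word in the }e_i,e_{\bar i})$$
act nontrivially on $M_\mu$. This proves the claim.

The action is therefore continuous, and it extends uniquely to a continuous action of $\bigoplus_\alpha U_\alpha[[\hbar]]$. Restrict this action to the other choice of $\mathcal R$. By density, the two constructions are mutually inverse and preserve morphisms. They preserve weight spaces because $\iota(q^h)=e^{\hbar h/2}$.

The element $F$ has weight zero, so by the same boundedness argument it acts on $M\otimes N$. By Theorem A(3), it is a natural isomorphism from the quantum tensor product to the classical one.

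**Part 2.** Take for $\mathbb K$ the completed algebraic closure of $\mathbb C((\hbar))$. It is algebraically closed, of characteristic zero, and has the cardinality of the continuum. So for any transcendental $q_0\in\mathbb C$ there is a field isomorphism $\mathbb K\cong\mathbb C$ sending $q$ to $q_0$. The two algebras are defined over $\mathbb Q$ and $\mathbb Q(q)$, and integer weights are preserved. Transport part 1 along this isomorphism.

**Part 3.** Take $\mathbb K=\mathbb C((\hbar))$. For a finite-dimensional $U_q^0$-module $E$ of weight $\lambda$, let $\mathsf V(E)$ be the quotient of $U_q\otimes_{U_q^{\ge0}}E$ by its largest submodule meeting $E$ trivially. A vector of weight $\lambda-\alpha$ lies in that submodule exactly when $(U_q^+)_\alpha$ kills it. These are linear conditions, so $\mathsf V$ commutes with direct sums and with field extension. It takes simple modules to simple modules.

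By (G3), $\mathbb K\otimes V^q(\lambda)_\lambda$ is a module over a nondegenerate Clifford superalgebra, so it is semisimple. Hence $\mathbb K\otimes V^q(\lambda)$ is a direct sum of simple modules of highest weight $\lambda$.

The classical Clifford superalgebra is split over $\mathbb C$. So the simple objects of $\mathcal O(\mathbb K)$ of highest weight $\lambda$ are $\mathbb K\otimes V(\lambda)$ and its parity shift. By part 1, $\mathbb K\otimes V^q(\lambda)$ is a direct sum of these. By (G3), there are $m_\lambda$ summands, and both kinds occur when $m_\lambda=2$. This proves the character formula.

Let $V_A$ be the $A$-form of $V^q(\lambda)$ used in [GJKK], or any $U_A$-submodule that is a direct sum of lattices in the weight spaces. The weight spaces of $N=\mathbb C[[\hbar]]\otimes_AV_A$ are closed. So $N$ is stable under $\mathfrak g$, by density. By Theorem A(1), the $\mathfrak g$-module $N/\hbar N$ is the classical limit $V_A/(q-1)V_A$.

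Viewed as a $\mathfrak g$-module over $\mathbb C$, the space $\mathbb K\otimes V^q(\lambda)$ is a direct sum of copies of $V(\lambda)$ and $\Pi V(\lambda)$. The same therefore holds for $N$ and for $N/\hbar N$. Comparing highest weight spaces shows that $N/\hbar N$ has $m_\lambda$ summands. If $m_\lambda=2$, then $N$ is the direct sum of two nonzero isotypic lattices, and each survives modulo $\hbar$. ∎

## 5. Proof of Theorem C

Let $Z$ be the supercenter of $U_q$. For $z\in Z$, let $\chi(z)$ be its component in $U_q^0$ under the triangular decomposition. On elements of weight zero, this projection is a $U_q^0$-bimodule map. So $\chi(z)$ supercommutes with every $k_{\bar i}$, and by (G1) it is a Laurent polynomial in the $q^{k_i}$. The element $z$ acts on highest weight vectors of weight $\lambda$ by $\chi(z)(q^\lambda)$. This $\chi$ is the Harish-Chandra map.

### 5.1. The upper bound

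By Theorem A, every $\hbar$-coefficient of $\iota(z)$ is supercentral in $U$. Evaluate $\iota(z)$ on the modules $\mathbb K\otimes V(\lambda)$ and use (S). This shows that $Z$ is even, that $\chi$ is injective, and that $\chi(z)$ is symmetric. It also shows that substituting $(t,t^{-1})$ for $(q^{k_{n-1}},q^{k_n})$ in $\chi(z)$ gives a result independent of $t$.

For any signs $\varsigma_1,\dots,\varsigma_n$, the map $L_{ij}\mapsto\varsigma_{|j|}L_{ij}$ is an automorphism of $U_q$, because $S$ is $\mathfrak t$-invariant. These automorphisms commute with $\chi$. So $\chi(Z)$ is graded by the parities of the exponents of the $q^{k_i}$. In a symmetric homogeneous element these parities are all equal. Therefore
$$\chi(Z)\subset\Lambda_n\oplus\kappa\Lambda_n. \tag{9}$$

### 5.2. Bubbles

We use Savage's idea [Sa] of taking traces of words in two odd operators, and we prove the identities we need.

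Let $g\in\operatorname{End}V$ be given by $gv_i=g_iv_i$, where $g_i=q^{2|i|-2n-1}$. Put $\operatorname{tr}(Y)=\operatorname{str}(gY)$. We use the same symbol for partial traces. Note that $\operatorname{tr}(1)=0$.

The definition of $S$ gives
$$\operatorname{tr}_2(T)v_i=\Big(q^{\operatorname{sgn}i}g_i+\xi\sum_{j>i}\operatorname{sgn}(j)g_j\Big)v_i=v_i.$$
Hence $\operatorname{tr}_2(T^{\pm1})=1$. We also have
$$\operatorname{tr}_2\big(T^{\pm1}(Y\otimes1)T^{\mp1}\big)=\operatorname{tr}(Y)\cdot1\qquad(Y\in\operatorname{End}V). \tag{10}$$
To see this, apply $\operatorname{tr}_3$ to the braid relation $T_{23}^{\pm1}T_{12}T_{23}^{\mp1}=T_{12}^{\mp1}T_{23}T_{12}^{\pm1}$. The result is (10) for every second leg $Y$ of $T$. These legs span $\operatorname{End}V$, since $T=P$ at $q=1$.

Let $\Delta_V:U_q\to U_q\otimes\operatorname{End}V$ be the coproduct followed by the natural representation in the second factor. Let $\mathcal E$ be the supercentralizer of its image. Number the factors of $U_q\otimes(\operatorname{End}V)^{\otimes2}$ by $0,1,2$, so that $(\Delta_V\otimes1)L=L_{02}S_{12}$.

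If $Y\in\mathcal E$, then $Y_{01}$ commutes with $L_{02}S_{12}$. Conjugating by $P$, we obtain $L_{01}^{-1}Y_{02}L_{01}=TY_{01}T^{-1}$. Apply $\operatorname{tr}_2$ and use (10). This shows that $\operatorname{tr}Y$ commutes with $L$. Hence
$$\operatorname{tr}(\mathcal E)\subset Z.$$
Since $Z$ is even, odd elements of $\mathcal E$ have trace zero.

The odd matrix $\gamma=\sqrt{-1}\sum_{i=1}^n(E_{-i,i}-E_{i,-i})$ supercommutes with $\mathfrak g$, and $\gamma^2=1$. Put
$$a=1\otimes\gamma,\qquad b=L^{-1}aL,\qquad X=ab,\qquad y=X+X^{-1}.$$
The element $a$ supercommutes with the images of both $\Delta_V$ and $\Delta_V^{op}$. By (2), $L\Delta_VL^{-1}=\Delta_V^{op}$. Hence $a,b\in\mathcal E$.

For a formal variable $u$, put
$$w=(b-ua)^{-1},\qquad O=1+u\xi\operatorname{tr}(aw)=1+\xi\sum_{k\ge1}u^k\operatorname{tr}(X^k)\in Z[[u]].$$

**Lemma 4.** *With $s=u+u^{-1}$,*
$$O\otimes1=\Delta_V(O)\Big(1-\xi^2\frac{sy-4}{(s-y)^2}\Big).$$

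The factor on the right is familiar from the work of Jones and Nazarov on Hecke–Clifford algebras [JN].

*Proof.* For $Y\in\mathcal E$, write $Y$ for $Y_{01}$ and $Y'$ for $(\Delta_V\otimes1)Y$. Unprimed elements supercommute with primed ones, and $\operatorname{tr}_2Y'=\Delta_V(\operatorname{tr}Y)$. In particular $\operatorname{tr}_2w'=0$. Put $O'=\Delta_V(O)$, which commutes with $\mathcal E$.

We have $Tb'=bT$. Since $S$ commutes with $\gamma\otimes1$, we also have $Ta=a'T$. With $T-T^{-1}=\xi$, this gives
$$Ta'=aT+\xi(a'-a),\qquad T^{-1}aT=a'+\xi(a'-a)T.$$
Therefore $T(b'-ua')=(b-ua)T+u\xi(a-a')$. Multiplying by $w$ on the left and by $w'$ on the right gives
$$wT=Tw'+u\xi\,w(a-a')w'. \tag{11}$$
Taking $\operatorname{tr}_2$ of (11) gives $\operatorname{tr}_2(T^{\pm1}w')=wO'$.

Now multiply (11) on the left by $T^{-1}a$:
$$T^{-1}awT=a'w'+\xi(a'-a)Tw'+u\xi\,T^{-1}aw(a-a')w'. \tag{12}$$
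We use $a'T=Ta$ and $T^{-1}a'=aT^{-1}$, and move unprimed factors past primed ones with the appropriate signs. This gives
$$\operatorname{tr}_2\big((a'-a)Tw'\big)=-(wa+aw)O',$$
$$\operatorname{tr}_2\big(T^{-1}aw(a-a')w'\big)=-\big((wa)^2+(aw)^2\big)O'.$$
Take $\operatorname{tr}_2$ of (12), using (10) on the left side. Since $wa=(X-u)^{-1}$ and $aw=(X^{-1}-u)^{-1}$, we obtain
$$O=O'\Big(1-\xi^2\Big[\frac{uX}{(X-u)^2}+\frac{uX^{-1}}{(X^{-1}-u)^2}\Big]\Big).$$
The expression in square brackets equals $(sy-4)/(s-y)^2$. ∎

Define
$$\eta(m)=\frac{2(q^{2m+1}+q^{-2m-1})}{q+q^{-1}}.$$

**Lemma 5.** *The series $O$ acts on highest weight vectors of weight $\lambda\in\mathbb Z^n$ by*
$$O_\lambda=\prod_{i=1}^n\frac{s-\eta(\lambda_i-1)}{s-\eta(\lambda_i)}.$$

*Proof.* Consider the top weight space $V^q(\lambda)_\lambda\otimes\langle v_1,v_{-1}\rangle$ of $V^q(\lambda)\otimes V$. Its weight is $\lambda+\epsilon_1$. Put
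$$H=q^{\lambda_1}E_{11}+q^{-\lambda_1}E_{-1,-1},\qquad N_-=k_{\bar1}\otimes E_{-1,1},\qquad N_+=k_{\bar1}\otimes E_{1,-1}.$$
On this space, $L^{\pm1}=H^{\pm1}\mp\xi N_-$ and $aL^{\pm1}a=H^{\mp1}\mp\xi N_+$. Consequently
$$\begin{aligned}y&=(H+\xi N_+)(H-\xi N_-)+(H^{-1}+\xi N_-)(H^{-1}-\xi N_+)\\&=q^{2\lambda_1}+q^{-2\lambda_1}+\xi^2k_{\bar1}^2=\eta(\lambda_1).\end{aligned}$$
We have $\eta(m+1)+\eta(m-1)=(2+\xi^2)\eta(m)$ and $\eta(m+1)\eta(m-1)=\eta(m)^2+4\xi^2$. So Lemma 4 gives
$$\frac{O_\lambda}{O_{\lambda+\epsilon_1}}=\frac{(s-\eta(\lambda_1+1))(s-\eta(\lambda_1-1))}{(s-\eta(\lambda_1))^2}.$$

The claimed product satisfies the same recursion. The quotient of $O_\lambda$ by that product is a power series in $u$ whose coefficients are symmetric Laurent polynomials in the $q^{\lambda_i}$. They are invariant under $\lambda_1\mapsto\lambda_1+1$, so they are constant.

On the trivial module $X=1$, so $O_0=1$. The product is also $1$ at $\lambda=0$, because $\eta(-1)=\eta(0)$. ∎

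Put $p_k=\sum_i(x_i^k-x_i^{-k})$. Make the invertible formal change of variable $s=2(t+t^{-1})/(q+q^{-1})$. Lemma 5 becomes
$$\log\chi(O)=\sum_{k\ge1}\frac{q^k-q^{-k}}{k}\,p_k\,t^k.$$
So the images of the bubbles generate the same algebra as the $p_k$. The element $\kappa$ is central, and $\kappa^2=x_1\cdots x_n$. In view of (9), the next lemma completes the proof of Theorem C.

### 5.3. Generators of $\Lambda_n$

**Lemma 6.** *The algebra $\Lambda_n$ is generated by the $p_k$, $k\ge1$, and $(x_1\cdots x_n)^{\pm1}$.*

*Proof.* Let $\Lambda_n'\subset\Lambda_n$ be the subalgebra that these elements generate. Put
$$\omega_i=\prod_{j\ne i}\frac{1-x_ix_j}{x_i-x_j},\qquad\Gamma(t)=\prod_j\frac{1-tx_j}{t-x_j}.$$
We first show that
$$\sum_i\omega_ix_i^m\in\Lambda_n'\qquad(m\in\mathbb Z). \tag{13}$$
This expression is the sum of the residues of $t^m\Gamma(t)\,dt/(1-t^2)$ at the points $x_i$. The other possible poles are $0$, $\infty$ and $\pm1$. Near $t=0$,
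$$\Gamma(t)=(-1)^n(x_1\cdots x_n)^{-1}\exp\Big(-\sum_{k\ge1}p_kt^k/k\Big).$$
Also $\Gamma(t^{-1})=\Gamma(t)^{-1}$ and $\Gamma(\pm1)=(\pm1)^n$. So the residues at these four points lie in $\Lambda_n'$, and the residue theorem gives (13).

Now use induction on $n$. The cases $n\le1$ are clear. Setting $(x_{n-1},x_n)=(t,t^{-1})$ defines a map $\Lambda_n\to\Lambda_{n-2}$. By induction, its restriction to $\Lambda_n'$ is surjective. It remains to show that its kernel lies in $\Lambda_n'$.

The kernel consists of the symmetric multiples of $\prod_{i<j}(1-x_ix_j)$. So it is spanned by the elements
$$D_{\mathbf m}=\det(x_i^{m_j})\prod_{i<j}\frac{1-x_ix_j}{x_i-x_j},\qquad\mathbf m\in\mathbb Z^n.$$
Expanding the determinant along its first column gives
$$D_{\mathbf m}=\sum_i\omega_ix_i^{m_1}\,D_{(m_2,\dots,m_n)}(x_1,\dots,\widehat{x_i},\dots,x_n).$$
By induction, the last factor is a polynomial in the elements $p_k-x_i^k+x_i^{-k}$ and $(x_1\cdots x_n/x_i)^{\pm1}$, and this polynomial is the same for all $i$. So the last factor equals $\sum_l\phi_lx_i^l$, with $\phi_l\in\Lambda_n'$ independent of $i$. By (13), $D_{\mathbf m}\in\Lambda_n'$. ∎
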